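\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Eb}{\overline{\mathcal E}}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\newcommand{\Vd}{V_{\mathrm{dist}}}
\newcommand{\Vs}{V_{\mathrm{sel}}}
\newcommand{\Vc}{V_{\mathrm{core}}}

\title[Crystallization to a prescribed structure]{Crystallization to a prescribed structure for a one-well two-body potential}
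\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study identical particles in $\R^d$, $d\ge2$, at zero temperature, with the two-body energy
$$
\E[V](Y)=\frac12\sum_{y\ne z\in Y}V(|y-z|),
$$
and we determine which periodic structures can be the unique ground state. A periodic set $X$ occurs if and only if its distribution of distances is not a convex combination of those of other periodic sets. In that case $V$ can be taken smooth, of finite range, and with a single well. The minimal energy of $N$ particles is then $N$ times the energy per particle of $X$ up to $O(N^{1-1/d})$, and the excess energy of any configuration controls its local distance from $X$. At fixed density the analogous criterion holds with $V$ convex and decreasing.

As a consequence, open sets of potentials, containing one-well potentials, crystallize to the simple cubic lattice, to the body-centered cubic lattice and to diamond. Every space group is the symmetry group of the ground state of a one-well potential. The honeycomb and kagome structures can be unique ground states under pressure but not at zero pressure, and $\Z^d$ can be the unique ground state at zero pressure exactly when $d\le3$.
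\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The minimization problem}
Let $d\ge2$. A \emph{potential} is a continuous function $V:(0,\infty)\to\R$ with $V(r)=O(r^{-p})$ as $r\to\infty$, for some $p>d$. For finite $Y\subset\R^d$ we set
$$
\E[V](Y):=\frac12\sum_{y\neq z\in Y}V(|y-z|),\qquad \E[V](N):=\inf\{\E[V](Y):\ \sharp Y=N\}.
$$
We call $V$ a \emph{one-well potential} if $V(0^+)=+\infty$ and, for some $r_0$, it is nonincreasing on $(0,r_0)$ and nondecreasing on $(r_0,\infty)$.

The crystallization problem asks when minimizers become periodic for large $N$, and which periodic structures appear \cite{BL}. A one-well potential prefers one distance and no angle, so one might expect only close packings. B\'etermin, De Luca and Petrache \cite{BDP} showed that a wide well can favour the square lattice instead. In this paper we characterize all the periodic structures that occur as unique ground states, in every dimension. It turns out that the one-well shape is no restriction: a structure that is singled out by some radial pair potential is singled out by a one-well potential.

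A \emph{crystal} is a nonempty finite union $Y$ of translates of a lattice of rank $d$. We write $\rho_Y$ for its density and $\langle\psi\rangle_Y$ for the average over $Y$ of a periodic function $\psi$. Its \emph{distance distribution} and its energy per particle are
\begin{equation}\label{defm}
m_Y(r):=\big\langle\sharp\{z\in Y:\ |z-y|=r\}\big\rangle_Y\quad(r>0),\qquad \Eb[V](Y):=\frac12\sum_{r}m_Y(r)V(r).
\end{equation}
The numbers $m_Y(r)$ are the coefficients of the average theta series of $Y$. The \emph{enthalpy} per particle at pressure $P$ is
$$
\HH[V,P](Y):=\Eb[V](Y)+P/\rho_Y .
$$

\begin{definition}[extremal crystals]\label{def:ext}
A crystal $X$ is \emph{extremal} if, in every finite convex combination
\begin{equation}\label{mix}
m_X=\sum_i\lambda_i\,m_{Y_i},\qquad \lambda_i>0,\quad\sum_i\lambda_i=1,
\end{equation}
all the crystals $Y_i$ are congruent to $X$. It is \emph{extremal at fixed density} if this holds whenever $\rho_{Y_i}=\rho_X$ for all $i$.
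\end{definition}

If \eqref{mix} holds and $X$ minimizes $\Eb[V]$, then by \eqref{defm} every $Y_i$ is a minimizer too. Hence extremality is necessary for $X$ to be a unique ground state.

\subsection{Description of the main results}
Fix a crystal $X$, with lengths measured so that its minimal distance is $1$. A \emph{copy} of $X$ is its image under an isometry, and $B(y,R)$ denotes an open ball. We say that $Y$ is \emph{$\ep$-close to $Z$ on $B$} if every point of $Y\cap B$ is at distance at most $\ep$ from a point of $Z$, and every point of $Z\cap B$ is at distance at most $\ep$ from exactly one point of $Y$. For $y\in Y$ and $R\ge1$ let
\begin{equation}\label{defdelta}
\delta_R(y):=\min\Big\{\tfrac1{10},\ \inf\{\ep:\ Y\text{ is $\ep$-close to a copy of $X$ on }B(y,R)\}\Big\}.
\end{equation}
For a crystal $Y$ we put $\Delta_R(Y):=\langle\delta_R^2\rangle_Y$.

\begin{definition}[crystallization]\label{def:cryst}
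The pair $(V,P)$ \emph{crystallizes to $X$} if for every $R\ge1$ there is $c_R>0$ such that
\begin{equation}\label{cryst}
\HH[V,P](Y)\ge\HH[V,P](X)+c_R\,\Delta_R(Y)\qquad\text{for every crystal }Y.
\end{equation}
\end{definition}

If $\Delta_R(Y)=0$ for all $R$, then $Y$ is a copy of $X$. So \eqref{cryst} makes $X$ the unique minimizer of the enthalpy. Here and below, uniqueness is meant up to isometry.

\begin{theorem}\label{thm1}
For a crystal $X\subset\R^d$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is extremal.
\item[(ii)] For some potential $V$, $X$ is the unique minimizer of $\Eb[V]$ among crystals.
\item[(iii)] There is a one-well potential $V\in C^\infty(0,\infty)$ such that $(V,0)$ crystallizes to $X$, with $V'<0$ on $(0,r_0)$, $V'>0$ on $(r_0,r_1)$ and $V=0$ on $[r_1,\infty)$ for some $r_0<r_1$.
\end{enumerate}
For the potential in {\rm(iii)},
\begin{equation}\label{thermo}
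N\,\Eb[V](X)\le\E[V](N)\le N\,\Eb[V](X)+O(N^{1-1/d}),
\end{equation}
and every configuration $Y$ of $N$ points satisfies
\begin{equation}\label{finite}
\E[V](Y)\ge N\,\Eb[V](X)+c_R\sum_{y\in Y}\delta_R(y)^2 .
\end{equation}
\end{theorem}

Thus, for fixed $R$ and $\ep$, a minimizer is $\ep$-close to a copy of $X$ on the $R$-neighborhood of all but $O(N^{1-1/d})$ of its particles. When the density is prescribed, no well is needed.

\begin{theorem}\label{thm2}
For a crystal $X\subset\R^d$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is extremal at fixed density.
\item[(ii)] For some potential $V$, $X$ is the unique minimizer of $\Eb[V]$ among crystals of density $\rho_X$.
\item[(iii)] There are $P>0$ and $V\in C^\infty(0,\infty)$ such that $(V,P)$ crystallizes to $X$, with $V(0^+)=+\infty$, $V'<0<V''$ on $(0,r_1)$ and $V=0$ on $[r_1,\infty)$ for some $r_1$.
\end{enumerate}
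\end{theorem}

These potentials can be perturbed. Differentiating the enthalpy with respect to shifts of the sublattices and to linear deformations shows that a minimizer $X$ of $\HH[V,P]$, with $V$ as above, is in \emph{equilibrium for $(V,P)$}:
\begin{equation}\label{equil}
\sum_{v\in X-x,\ v\ne0}V'(|v|)\frac{v}{|v|}=0\quad(x\in X),\qquad
\frac12\Big\langle\sum_{v\in X-x,\ v\ne0}V'(|v|)\frac{v\otimes v}{|v|}\Big\rangle_X=-\frac P{\rho_X}\,\mathrm{Id}.
\end{equation}
These finitely many conditions are the only constraints on small perturbations. Call $X$ \emph{symmetric} if the linear parts of its symmetries act irreducibly on $\R^d$, and the stabilizer of each $x\in X$ fixes no other point of $\R^d$.

\begin{theorem}\label{thm3}
Let $q:=6d+14$. The pairs $(V,P)$ in Theorem \ref{thm1} (where $P=0$) and Theorem \ref{thm2} can be chosen so that, for some $\ep>0$, the following holds for all $W\in C^2(0,\infty)$ with $|W|+|W'|+|W''|\le\ep(1+r)^{-q}$.
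\begin{enumerate}
\item[(a)] If $X$ is in equilibrium for $(V+W,\widetilde P)$, where $\widetilde P=0$ if $P=0$, then $(V+W,\widetilde P)$ crystallizes to $X$.
\item[(b)] Let $X$ be symmetric. If $P=0$, then $(V+W,0)$ crystallizes to $tX$ for some $t>0$. If $P>0$, then for every $t\in(1-\ep,1+\ep)$ there is $P_t>0$ such that $(V+W,P_t)$ crystallizes to $tX$.
\end{enumerate}
\end{theorem}

Our last result checks the criterion for the classical structures.

\begin{theorem}\label{thm4}\hfill
\begin{enumerate}
\item[(a)] The following crystals are extremal: the triangular and square lattices; the simple, body-centered and face-centered cubic lattices; diamond; the hexagonal close packing.
\item[(b)] The honeycomb and kagome structures are extremal at fixed density, but not extremal.
\item[(c)] For $d\ge4$ the lattice $\Z^d$ is not extremal.
\item[(d)] Every crystallographic group in $\R^d$ is the full symmetry group of an extremal crystal.
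\end{enumerate}
\end{theorem}

All the crystals in (a) and (b) are symmetric, except for the hexagonal close packing. For instance, diamond is the ground state for a whole neighborhood of a one-well potential. It is also the unique ground state of a convex repulsive potential on an interval of densities.

The potentials are designed for the target $X$, and they are not explicit, since some constants come from compactness. Their well lies beyond the nearest-neighbor distance. We prove nothing about a potential given in advance, such as the $12$--$6$ Lennard-Jones potential, and we do not claim that finite minimizers are exact subsets of $X$.

\subsection{Previous results on crystallization}
For one-well potentials in the plane, the triangular lattice was obtained by Heitmann and Radin \cite{HR}, Radin \cite{R} and Theil \cite{T}. The square lattice was obtained in \cite{BDP}, in the form \eqref{thermo} and under concrete hypotheses on $V$. The results on the honeycomb \cite{EL,FES,MS}, the earlier result on the square lattice \cite{MPS}, and the theorem of Flatley and Theil on the face-centered cubic lattice \cite{FT} all use three-body terms. Each of these proofs rests on the local geometry of one structure.

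At fixed density, the linear programming method of Cohn and Kumar \cite{CK07} gives the optimality of the $E_8$ and Leech lattices for all completely monotone functions of the squared distance \cite{CKMRV}. The same statement for the triangular lattice appears in the recent preprint \cite{OAI}; see \cite{CCV,FP} for uniqueness. S\"ut\H{o} \cite{S1,S2} used potentials whose Fourier transform is nonnegative and compactly supported, possibly with an added short-range repulsion. He found lattice ground states, among them the body-centered and face-centered cubic lattices at distinguished densities. These potentials have infinite range, and at the other densities that he treats their ground states are degenerate.

We know of no earlier proof that a one-well potential selects the simple cubic lattice, the body-centered cubic lattice or diamond.

\subsection{Previous literature on the inverse problem and comparison with our results}
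Rechtsman, Stillinger and Torquato designed radial potentials numerically for targets including the simple cubic lattice and diamond \cite{RST1,RST2}. Edlund, Lindgren and Jacobi \cite{ELJ} carried out such designs in Fourier space. Marcotte, Stillinger and Torquato \cite{MST1,MST2} and Jain, Errington and Truskett \cite{JET} found numerical evidence that convex decreasing potentials can stabilize the square, honeycomb, simple cubic and diamond structures over a range of densities. Theorems \ref{thm2}--\ref{thm4} prove that such potentials exist, although they do not cover the specific functions proposed there.

The closest rigorous work is by Cohn and Kumar \cite{CK09}. They asked which configurations are unique ground states of a radial pair potential, and whether the potential can be decreasing and convex. For finite configurations they answered the first question by the criterion from which Definition \ref{def:ext} is adapted, using one well for each distance. They answered the second question for four spherical configurations. They left open the case of infinite configurations in Euclidean space. Theorems \ref{thm1} and \ref{thm2} answer both questions for all periodic configurations. Examples of noncongruent crystals with equal distance distributions, which therefore fail both criteria, are given in \cite{WT}.

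In infinite volume the competitors have periods of unbounded size, and there is no a priori reason why an extreme point should be singled out by a smooth potential of finite range. We deal with this by a rigidity statement, Theorem \ref{thm:rigid}, which leaves only finitely many competitors. On the line, periodicity follows from finite local complexity and a spectral gap by an argument of Iosevich and Kolountzakis \cite{IK}; see \cite[Theorem 5.1]{KL}. We combine their idea with the half-space compactness argument of Boyle and Lind \cite{BoL}. For uniformly discrete spectra, compare Lev and Olevskii \cite{LO}.

Two further ideas come from \cite{T} and are also used in \cite{BDP}: removing crowded particles, and controlling long bonds by short-scale distortion. The resummation identities of those papers depend on the particular lattice. We replace them by a decomposition into finite self-stresses, in the sense of rigidity theory \cite{Co}.

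\subsection{Summary of the construction of $V$}
Up to a final truncation, our potential is
$$
V=f+\ep\,(g*g+\Vd+\eta \Vs)+M'\Vc ,
$$
with $\eta,\ep$ small and $M'$ large. The terms have the following roles.
\begin{enumerate}
\item $\Vd$ penalizes distances which do not occur in $X$.
\item $g*g$ penalizes frequencies whose length does not occur in the dual lattice of $X$. Only finitely many sets escape both penalties, and they are crystals (Section \ref{sec:rigid}).
\item $\Vs$ selects $X$ among these crystals. Extremality is used only here (Section \ref{sec:coercive}).
\item $f$ has the required shape, and $X$ is one of its many minimizers. It can therefore dominate the previous terms without changing the ground state (Section \ref{sec:shape}).
\item $\Vc$ keeps the particles apart.
\end{enumerate}
The truncation and Theorem \ref{thm3} rely on the perturbation estimate of Section \ref{sec:pert}.

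We call a set \emph{separated} if its distances are at least $1/2$. We call $(V,P)$ \emph{coercive} if \eqref{cryst} holds for all separated crystals. Constants $C$ may depend on $X$ and on objects already fixed, but never on $Y$, and they depend on $R$ only where indicated. We use $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$ and $\mu_Y=\sum_{y\in Y}\delta_y$, and we identify radial functions with their profiles.

\section{Rigidity of sets with discrete distances and discrete radial spectrum}\label{sec:rigid}

\begin{theorem}[finitely many competitors]\label{thm:rigid}
Let $\D,\K\subset(0,\infty)$ have finitely many elements in each bounded interval, and let $\Sigma:=\{\xi\in\R^d:|\xi|\in\K\cup\{0\}\}$. Let $\F(\D,\K)$ be the family of nonempty sets $Y\subset\R^d$ such that
$$
|y-z|\in\D\quad\text{for all }y\ne z\in Y,\qquad \operatorname{supp}\hat\mu_Y\subset\Sigma .
$$
Then every member of $\F(\D,\K)$ is a crystal, and there are finitely many members up to congruence.
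\end{theorem}

\begin{proof}
Write $\F=\F(\D,\K)$. The distances are bounded below, so every sequence in $\F$ has a subsequence which converges locally, and the measures $\mu_Y$ then converge as tempered distributions. The limit belongs to $\F\cup\{\emptyset\}$. The family is also invariant under isometries.

\medskip
\textbf{Step 1: Two members $Y,Y'$ of $\F\cup\{\emptyset\}$ which agree on an open half-space are equal.}
We may assume that $\sigma:=\mu_Y-\mu_{Y'}$ is supported in $\{x_d\ge0\}$. Fix $\xi'\in\R^{d-1}$. The line $\{\xi'\}\times\R$ is not contained in the closed set $\Sigma$. So there are a neighborhood $O$ of $\xi'$ and an open interval $I$ such that $O\times I$ misses $\Sigma$.

Let $\hat\varphi\in C_c^\infty(O)$ and $\zeta\in C_c^\infty(\R)$. The function $u:=\sigma*(\varphi\otimes\zeta)$ is bounded and smooth, it vanishes for $x_d<-C$, and $\hat u$ vanishes on $\R^{d-1}\times I$. Hence each $u(x',\cdot)$ vanishes on a half-line and has Fourier transform vanishing on $I$. Multiply it by a nonzero Schwartz function with narrow spectrum, which has only isolated zeros. The product is an $L^2$ function supported on a half-line, whose Fourier transform vanishes on an interval. It is zero by the F.\ and M.\ Riesz theorem. Thus $u=0$ for all $\varphi,\zeta$, and $\hat\sigma$ vanishes on $O\times\R$. Since $\xi'$ is arbitrary, $\sigma=0$.

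\medskip
\textbf{Step 2: Every member of $\F$ meets all balls of some fixed radius.}
Otherwise there are $Y_j\in\F$ missing open balls whose radii tend to infinity. Enlarge each ball until its boundary meets $Y_j$, and translate such a boundary point to the origin. A subsequential limit contains $0$ and misses an open half-space. This contradicts Step 1 with $Y'=\emptyset$.

\medskip
\textbf{Step 3: For some $R$, two members of $\F$ which agree on a ball of radius $R$ are equal.}
Otherwise there are $Y_j\neq Y_j'$ agreeing on open balls whose radii tend to infinity. Enlarging, translating, and exchanging the two sets if necessary, we may assume that $0$ lies on the boundary of the ball and belongs to $Y_j\setminus Y_j'$. Subsequential limits $Y,Y'$ agree on an open half-space, which is exhausted by the balls. So $Y=Y'$ by Step 1, and there are $y_j\in Y_j'$ with $0\ne y_j\to0$.

By Step 2 the half-space contains affinely independent points $z^0,\dots,z^d$ of $Y$. They are limits of points $z^i_j\in Y_j\cap Y_j'$. The numbers $|z_j^i|$ and $|z^i_j-y_j|$ belong to $\D$ and have the same limit, so they are equal for large $j$. A point is determined by its distances from $d+1$ affinely independent points. Hence $y_j=0$, a contradiction.

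\medskip
\textbf{Step 4: Conclusion.}
The sets $(Y-y)\cap B(0,R)$, for $y\in Y\in\F$, have bounded cardinality and their distances lie in a finite set. So there are finitely many of them up to orthogonal maps. By Step 3 there are finitely many pairs $(Y,y)$ up to isometry. In particular the symmetry group of $Y$ has finitely many orbits on $Y$, and it is cocompact by Step 2. It is discrete, because $Y$ is discrete and affinely spans $\R^d$. By Bieberbach's theorem it contains a lattice of translations of rank $d$.
\end{proof}

\section{Construction of a coercive potential}\label{sec:coercive}

\subsection{Local models}\label{sec:models}
In this subsection $\F$ is any finite union of congruence classes of crystals with minimal distance at least $1$. Fix $\ell>1$ such that, for each $Z\in\F$, every orbit in $Z$ of its symmetry group meets every ball of radius $\ell-1$. The next two elementary lemmas are proved in Appendix \ref{app}.

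\begin{lemma}[nearby crystals]\label{lem:near}
There are $R_1,\ep_1,C_1>0$ with the following property. If $Z,Z'\in\F$ and $Z'$ is $\ep$-close to $Z$ on $B(y,R_1)$, with $\ep\le\ep_1$, then $Z'=TZ$ for an isometry $T$ such that $|Tx-x|\le C_1\ep(1+|x-y|)$ for all $x\in\R^d$.
\end{lemma}

\begin{lemma}[finite rigidity]\label{lem:finrig}
Let $x_0,\dots,x_n$ affinely span $\R^d$. There is $C$ such that, if $\big||z_i-z_j|-|x_i-x_j|\big|\le\ep\le1$ for all $i,j$, then $\max_i|z_i-Tx_i|\le C\ep$ for some isometry $T$.
\end{lemma}

Fix $R_0\ge R_1+2\ell+2$ so large that every $Z\in\F$ has an affinely spanning subset in every ball of radius $R_0$. Fix $0<\ep_0<\min\{1/10,\ \ep_1/2,\ 1/(16C_1)\}$.

Let $Y$ be a separated crystal and $R\ge R_0$. A \emph{model of $y\in Y$ at scale $R$} is a $Z\in\F$ such that $Y$ is $(\ep_0/R)$-close to $Z$ on $B(y,3R)$. Let $\Gamma_R$ be the set of points which have a model at scale $R$, and let $\beta_R:=1-\langle 1_{\Gamma_R}\rangle_Y$ be the proportion of the others. We choose models $Z_y$, $y\in\Gamma_R$, compatibly with the periods of $Y$. We denote by $\pi_y:Y\cap B(y,3R)\to Z_y$ the nearest-point map, which is injective.

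\begin{lemma}[compatibility of models]\label{lem:compat}
If $y,y'\in\Gamma_R$ and $|y-y'|\le R$, there is an isometry $T$ with $TZ_y=Z_{y'}$ and $T\pi_yz=\pi_{y'}z$ for all $z\in Y\cap B(y,2R)$.
\end{lemma}
\begin{proof}
The two models are $(2\ep_0/R)$-close on $B(y,R_1)$. The isometry given by Lemma \ref{lem:near} moves the points of $B(y,2R+1)$ by at most $8C_1\ep_0<1/2$. So $T\pi_yz$ and $\pi_{y'}z$ are points of $Z_{y'}$ at distance less than $1$.
\end{proof}

We will often use double counting. If $t(y,z)$ has finite range and is invariant under simultaneous translation by a lattice of periods of $Y$, then
\begin{equation}\label{double}
\Big\langle\sum_{z\in Y}t(y,z)\Big\rangle_Y=\Big\langle\sum_{z\in Y}t(z,y)\Big\rangle_Y .
\end{equation}
The next lemma says that the different kinds of sites of a model appear in $Y$ in the right proportions, up to the defects.

\begin{lemma}[averaging over sites]\label{lem:avg}
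Let $\psi(Z,x)$, for $x\in Z\in\F$, be invariant under isometries, and let $\bar\psi(Z):=\langle\psi(Z,\cdot)\rangle_Z$. Then
$$
\Big|\big\langle1_{\Gamma_R}(y)\,\big(\psi(Z_y,\pi_yy)-\bar\psi(Z_y)\big)\big\rangle_Y\Big|\le C\beta_R\max|\psi| .
$$
\end{lemma}
\begin{proof}
For $x,x'\in Z$, let $\nu(x')$ be the proportion of $Z$ occupied by the symmetry orbit of $x'$. Let $n(x,x')\ge1$ be the number of points of that orbit at distance at most $\ell$ from $x$. By \eqref{double}, $\nu(x)n(x,x')=\nu(x')n(x',x)$. Therefore
$$
t(Z,x,x'):=1_{|x-x'|\le\ell}\ \frac{\nu(x')}{n(x,x')}\big(\psi(Z,x)-\psi(Z,x')\big)
$$
is antisymmetric in $x,x'$. It is invariant under isometries, and its sum over $x'$ is $\psi(Z,x)-\bar\psi(Z)$. So the average in the statement equals
$$
\Big\langle1_{\Gamma_R}(y)\sum_{z\in Y\cap B(y,\ell+1)}t(Z_y,\pi_yy,\pi_yz)\Big\rangle_Y.
$$
The terms with $z\in\Gamma_R$ cancel, by Lemma \ref{lem:compat} and \eqref{double}. Each $z\notin\Gamma_R$ occurs for at most $C$ points $y$, and $|t|\le2\max|\psi|$.
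\end{proof}

\subsection{Penalizing wrong distances and wrong frequencies}\label{sec:penal}
Let $\Lambda$ be a lattice of periods of $X$, let $\rho:=\rho_X$, and set
\begin{equation}\label{DK}
\D:=\{r:\ m_X(r)>0\},\qquad\K:=\{|\xi|:\ \xi\in\Lambda^*\setminus\{0\}\}.
\end{equation}
A continuous radial function $f$ on $\R^d$ is called \emph{neutral} if $f$ and $\hat f$ are $O(|\cdot|^{-p})$ for some $p>d$, $\hat f\ge0$, and $\hat f(\xi)=0$ whenever $|\xi|\in\K$. We then put $P_f:=\rho^2\hat f(0)/2$.

For a crystal $Y$ with period lattice $\Lambda_Y$ and for $\xi\in\Lambda_Y^*$, let $s_Y(\xi):=\langle e^{-2\pi i\xi\cdot y}\rangle_Y$. Poisson summation gives $\hat\mu_Y=\rho_Y\sum_\xi s_Y(\xi)\delta_\xi$ and
$$
2\Eb[f](Y)+f(0)=\rho_Y\sum_{\xi\in\Lambda_Y^*}\hat f(\xi)|s_Y(\xi)|^2 .
$$
Hence, for neutral $f$,
\begin{equation}\label{neutral}
\HH[f,P_f](Y)-\HH[f,P_f](X)=\hat f(0)\frac{(\rho_Y-\rho)^2}{2\rho_Y}+\frac{\rho_Y}2\sum_{\xi\ne0}\hat f(\xi)|s_Y(\xi)|^2\ \ge\ 0 .
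\end{equation}

We treat Theorem \ref{thm1} (\emph{Case I}) and Theorem \ref{thm2} (\emph{Case II}) together. Choose a radial Schwartz function $g$ with $\hat g\ge0$, such that the zero set of $\hat g$ is exactly $\Sigma$ in Case I and exactly $\Sigma\setminus\{0\}$ in Case II. Choose also an even Schwartz function $\Vd\ge0$ on $\R$ whose zeros in $[0,\infty)$ are exactly the points of $\D$, with $\Vd''>0$ there. Both are obtained by adding compactly supported functions with rapidly decreasing positive coefficients.

The function $g*g$ is neutral. The pressure $P_0:=P_{g*g}$ is zero in Case I and positive in Case II. Let
$$
A(Y):=\HH[g*g+\Vd,P_0](Y)-\HH[g*g+\Vd,P_0](X).
$$
By \eqref{neutral} and Parseval's identity,
\begin{equation}\label{defA}
A(Y)=\Eb[\Vd](Y)+\frac1{2\rho_Y}\operatorname{mean}_{\R^d}\big|g*\mu_Y-\rho\,\hat g(0)\big|^2 .
\end{equation}
For the rest of this section, $\F$ is the family of nonempty sets $Z$ with distances in $\D$ and with $g*\mu_Z\equiv\rho\,\hat g(0)$. It is invariant under isometries, it contains $X$, and it is contained in $\F(\D,\K)$. By Theorem \ref{thm:rigid}, Subsection \ref{sec:models} applies to it. In Case II all its members have density $\rho$, since the mean of $g*\mu_Z$ is $\rho_Z\hat g(0)$.

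\begin{lemma}[each defect has a cost]\label{lem:defect}
For $R\ge R_0$ and separated crystals $Y$ we have $\beta_R\le C_RA(Y)$.
\end{lemma}
\begin{proof}
For $y\in Y$ set
$$
a_S(y):=\E[\Vd]\big(Y\cap B(y,S)\big)+\int_{B(y,S)}|g*\mu_Y-\rho\,\hat g(0)|^2 .
$$
We claim that, for some $S=S(R)$, the inequality $a_S(y)<1/S$ implies $y\in\Gamma_R$. Otherwise there are separated crystals $Y_j\ni0$ in which $a_j(0)<1/j$ and $0$ has no model at scale $R$. A subsequence converges locally to a set $Z\ni0$, and $g*\mu_{Y_j}\to g*\mu_Z$ locally uniformly. It follows that $Z\in\F$. Then $Z$ is a model of $0\in Y_j$ for large $j$, a contradiction.

Hence $\beta_R\le S\langle a_S\rangle_Y$. Since $Y$ is separated, the balls $B(y,S)$ have bounded overlap, and \eqref{defA} gives $\langle a_S\rangle_Y\le C_SA(Y)$.
\end{proof}

\subsection{Selecting $X$}

\begin{proposition}[a coercive potential]\label{prop:coercive}
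Let $X$ be extremal in Case I, and extremal at fixed density in Case II. Then there is a smooth function $U$ on $[0,\infty)$, rapidly decreasing with all its derivatives, such that $(U,P_0)$ is coercive.
\end{proposition}
\begin{proof}
\textbf{Step 1: The selecting term.}
Let $X_1,\dots,X_k$ represent the congruence classes in $\F$ other than that of $X$. By hypothesis $m_X$ is not in the convex hull of the $m_{X_i}$. These functions and $m_X$ span a finite-dimensional space, on which restriction to some finite subset of $\D$ is injective. A separating linear functional is therefore given by finitely many weights on $\D$. Thus there is $\Vs\in C_c^\infty(0,\infty)$, constant near each point of $\D$, with
$$
\Eb[\Vs](X_i)\ge\Eb[\Vs](X)+1\qquad(1\le i\le k).
$$
If $k=0$ we take $\Vs=0$.

Let $Y$ be a separated crystal. Let $\kappa_R$ be the proportion of its points which lie in $\Gamma_R$ and whose chosen model is not a copy of $X$. There is $R_2\ge R_0$ such that, for $R\ge R_2$, the $\Vs$-interaction of any $y\in\Gamma_R$ with $Y$ equals that of $\pi_yy$ with $Z_y$. So Lemma \ref{lem:avg} gives
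\begin{equation}\label{sel}
\Eb[\Vs](Y)-\Eb[\Vs](X)\ge\kappa_R-C\beta_R\qquad(R\ge R_2).
\end{equation}
Set $U:=g*g+\Vd+\eta\Vs$ and $A'(Y):=\HH[U,P_0](Y)-\HH[U,P_0](X)$. By \eqref{sel} and Lemma \ref{lem:defect} at the scale $R_2$, we can fix $\eta>0$ so that $A'\ge A/2$. For every $R\ge R_2$, \eqref{sel} then gives $\eta\kappa_R\le A'+C\eta\beta_R$. Consequently
\begin{equation}\label{allcontrolled}
A+\beta_R+\kappa_R\le C_RA'\qquad(R\ge R_2).
\end{equation}

\textbf{Step 2: Small distortions.}
Since $\Delta_R$ increases with $R$, it suffices to consider $R\ge R_0$. Take $R'\ge\max\{R,R_2\}$ large in terms of $R$. Suppose that $y\in\Gamma_{R'}$ has a copy of $X$ as its model. For distinct $z,z'\in Y\cap B(y,R+1)$, the number $|\pi_yz-\pi_yz'|$ is then the point of $\D$ nearest to $|z-z'|$. The zeros of $\Vd$ are nondegenerate, so
$$
\big(|z-z'|-|\pi_yz-\pi_yz'|\big)^2\le C_R\Vd(|z-z'|).
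$$
The set $\pi_y(Y\cap B(y,R+1))$ affinely spans $\R^d$ and belongs to one of finitely many congruence classes. Lemma \ref{lem:finrig} gives an isometry $T$ with $|z-T\pi_yz|\le\ep$ on $Y\cap B(y,R+1)$, where
$$
\ep^2=C_R\,\E[\Vd]\big(Y\cap B(y,R+1)\big).
$$
If $\ep\le1/10$, then $Y$ is $\ep$-close to $TZ_y$ on $B(y,R)$. So $\delta_R(y)\le\ep$ in all cases. Averaging over $y$ and using \eqref{allcontrolled}, we obtain
$$
\Delta_R(Y)\le\beta_{R'}+\kappa_{R'}+C_R\Eb[\Vd](Y)\le C_RA'(Y).\qedhere
$$
\end{proof}

\section{Control of perturbations}\label{sec:pert}

In this section $X$ is any crystal with minimal distance $1$, and we use Subsection \ref{sec:models} with $\F$ the family of copies of $X$. Recall that $q=6d+14$, and set
\begin{equation}\label{norm}
\|W\|:=\sup_{r\ge1/2}r^q\big(|W(r)|+|W'(r)|+|W''(r)|\big).
\end{equation}

\subsection{Distortion at large scales}

\begin{lemma}\label{lem:scales}
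For $R\ge R_0$ and separated crystals $Y$ we have $\Delta_R(Y)\le CR^{d+4}\Delta_{R_0}(Y)$.
\end{lemma}
\begin{proof}
Fix $y\in Y$ and $\ep>\max\{\delta_{R_0}(z):z\in Y\cap B(y,2R)\}$. We show that $\delta_R(y)\le CR^2\ep$. The lemma then follows by squaring, bounding the maximum by the sum, and using \eqref{double}. We may assume that $R^2\ep$ is small. For each $z\in Y\cap B(y,2R)$ let $X_z$ be a copy of $X$ to which $Y$ is $\ep$-close on $B(z,R_0)$.

Given $w\in B(y,R)$, choose points $y=w_0,\dots,w_k=w$ on the segment $[y,w]$, with steps at most $1$ and $k\le R+1$. Starting from $z_0=y$, we find $z_j\in Y\cap B(w_j,\ell)$ inductively. Indeed, $X_{z_j}$ has a point in $B(w_{j+1},\ell-1)\subset B(z_j,R_0)$, and a point of $Y$ lies within $\ep$ of it.

The copies $X_{z_j}$ and $X_{z_{j+1}}$ are $2\ep$-close on $B(z_j,R_1)$. By Lemma \ref{lem:near} they differ by an isometry which moves the points of $B(y,2R)$ by at most $CR\ep$. Composing, we get $X_{z_k}=TX_y$, where $T$ and $T^{-1}$ move these points by at most $CR^2\ep$. Since $|w-z_k|<\ell$, we conclude that $w$ is within $CR^2\ep$ of $X_y$ if $w\in Y$, and within $CR^2\ep$ of $Y$ if $w\in X_y$.
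\end{proof}

\subsection{Localization of a periodic stress}

\begin{lemma}[decomposition into finite self-stresses]\label{lem:stress}
Let $R\ge1$, and let $w:\D\to[-1,1]$ vanish beyond $R$ and satisfy
\begin{equation}\label{stress}
\sum_{x'\ne x}w(|x-x'|)(x-x')=0\quad(x\in X),\qquad\Big\langle\sum_{x'\ne x}w(|x-x'|)(x-x')\otimes(x-x')\Big\rangle_X=0 .
\end{equation}
Then there are weights $\omega(Z,o;x,x')$, defined for copies $Z$ of $X$ and $o,x,x'\in Z$ with $x\ne x'$, which are invariant under isometries and have the following properties.
\begin{enumerate}
\item[(i)] $|\omega|\le CR^{d+4}$, and $\omega=0$ unless $x,x'\in B(o,C_0R)$, where $C,C_0$ depend only on $X$.
\item[(ii)] $\sum_{o\in Z}\omega(Z,o;x,x')=w(|x-x'|)$.
\item[(iii)] For all $o\in Z$ and all $u:Z\to\R^d$,
$$
\sum_{x\ne x'}\omega(Z,o;x,x')\,|x+u(x)-x'-u(x')|^2=\sum_{x\ne x'}\omega(Z,o;x,x')\,|u(x)-u(x')|^2 .
$$
\end{enumerate}
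\end{lemma}
\begin{proof}
\textbf{Step 1: Change of variables.}
Write $X=\{0,x_1,\dots,x_n\}+\Lambda$ with distinct cosets. Let $e_1,\dots,e_d$ be a basis of $\Lambda$, let $\nabla_k$ be the forward difference along $e_k$, and write $x_j=\sum_kt_{jk}e_k$. To $u:X\to\R$ we associate the functions on $\Lambda$
$$
u_0(\lambda):=u(\lambda),\qquad v_j(\lambda):=u(x_j+\lambda)-u_0(\lambda)-\sum_kt_{jk}\nabla_ku_0(\lambda).
$$
This change of variables and its inverse have finite range, and $v_j=0$ when $u$ is affine. Let $(\cdot,\cdot)$ be the inner product of $\ell^2(\Lambda)$. For finitely supported $u$ we can write
\begin{equation}\label{Omega}
\begin{aligned}
\Omega(u)&:=\sum_{x\ne x'}w(|x-x'|)\big(u(x)-u(x')\big)^2\\
&\phantom{:}=(u_0,a*u_0)+2\sum_j(v_j,b_j*u_0)+\sum_{i,j}(v_i,c_{ij}*v_j).
\end{aligned}
\end{equation}
Here $a$ is even, and all kernels are supported in $B(0,CR)$ and have $\ell^1$-norm at most $CR^d$.

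\medskip
\textbf{Step 2: Vanishing moments.}
The polarized form of \eqref{Omega} remains valid when only one of the two arguments is finitely supported. By the first condition in \eqref{stress}, it vanishes when the other argument is affine. Hence convolution with $a$ or $b_j$ annihilates affine functions. That is, these kernels have vanishing moments of orders $0$ and $1$.

Next take $u(x)=L\zeta(x/L)$ with $\zeta\in C_c^\infty(\R^d)$, and let $L\to\infty$. The second condition in \eqref{stress} gives $\Omega(u)=O(L^{d-1})$. Moreover $v_j$ and $b_j*u_0$ are $O(1/L)$. Therefore
$$
(u_0,a*u_0)=-\frac12\sum_{\lambda,\mu\in\Lambda}a(\mu)\big(u_0(\lambda+\mu)-u_0(\lambda)\big)^2=O(L^{d-1}).
$$
Dividing by $L^d$, we get $\int\sum_\mu a(\mu)(\mu\cdot\nabla\zeta)^2=0$ for every $\zeta$. So the second moments of $a$ vanish. Its third moments vanish because it is even.

\medskip
\textbf{Step 3: Factorization.}
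Let $h$ be a kernel supported in $B(0,CR)$. Telescoping along coordinate paths gives $h=(\sum h)\delta_0+\sum_k\nabla_kh_k$, with $|h_k|_{\ell^1}\le CR|h|_{\ell^1}$ and supports in $B(0,CR)$. After $m$ iterations,
$$
h=\sum_{|\alpha|<m}\gamma_\alpha\nabla^\alpha\delta_0+\sum_{|\alpha|=m}\nabla^\alpha h_\alpha,\qquad |h_\alpha|_{\ell^1}\le CR^m|h|_{\ell^1}.
$$
If the moments of $h$ of order less than $m$ vanish, then all $\gamma_\alpha$ vanish, by induction on $|\alpha|$.

We apply this to $b_j$ with $m=2$ and to $a$ with $m=4$, and we sum by parts twice in the first term of \eqref{Omega}. Let $L_s$ run over the operators $u\mapsto v_j$ and $u\mapsto\nabla^\alpha u_0$, $|\alpha|=2$. We obtain
$$
\Omega(u)=\sum_{s,t}(L_su,h_{st}*L_tu),\qquad|h_{st}|_{\ell^1}\le CR^{d+4},\quad\operatorname{supp}h_{st}\subset B(0,CR).
$$
Let $\Omega_0(u):=\sum_{s,t}L_su(0)\,(h_{st}*L_tu)(0)$. This quadratic form involves only the values of $u$ in $B(0,C_0R)$, and it does not change when an affine function is added to $u$. In particular it does not change when a constant is added. So it has the form
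$$
\Omega_0(u)=\sum_{x\ne x'}\omega_0(x,x')\big(u(x)-u(x')\big)^2,
$$
with $\omega_0$ symmetric and $|\omega_0|\le CR^{d+4}$. Since $\sum_\lambda\Omega_0(u(\cdot+\lambda))=\Omega(u)$, we have
$$
\sum_{\lambda\in\Lambda}\omega_0(x+\lambda,x'+\lambda)=w(|x-x'|).
$$

Finally, let $G$ be the symmetry group of $X$, and put
$$
\omega(Z,o;x,x'):=\frac1{[G:\Lambda]}\sum_{T}\omega_0(Tx,Tx'),
$$
where $T$ runs over the isometries with $TZ=X$ and $To=0$. There are at most $[G:\Lambda]$ of them, which gives (i). The isometries with $TZ=X$ form $[G:\Lambda]$ cosets of $\Lambda$, which gives (ii). Property (iii) is the affine invariance of $\Omega_0$, applied to each coordinate.
\end{proof}

\subsection{The perturbation estimate}
The components of the left-hand sides of \eqref{equil} are finitely many linear functionals of the potential, of the form $W\mapsto\sum_{r\in\D}\alpha_rW'(r)$. They are continuous for $\|\cdot\|$. Let $\phi_1,\dots,\phi_k$ be a basis of their span, and choose $B_1,\dots,B_k\in C_c^\infty(0,\infty)$ with $\phi_i(B_j)=\delta_{ij}$. Set
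\begin{equation}\label{proj}
\Pi W:=W-\sum_i\phi_i(W)B_i .
\end{equation}
Then $X$ is in equilibrium for $(\Pi W,0)$, and $\Pi W=W$ if $X$ is in equilibrium for $(W,0)$.

\begin{proposition}[equilibrium perturbations are quadratic]\label{prop:pert}
If $\|W\|<\infty$ and $X$ is in equilibrium for $(W,0)$, then every separated crystal $Y$ satisfies
\begin{equation}\label{pert}
\big|\Eb[W](Y)-\Eb[W](X)\big|\le C\|W\|\,\Delta_{R_0}(Y).
\end{equation}
Consequently, if $(V,P)$ is coercive, then so is $(V+W,P)$ for all such $W$ with $\|W\|$ small enough.
\end{proposition}
\begin{proof}
\textbf{Step 1: Finite range.}
Assume that $W$ vanishes on $[R,\infty)$, with $R\ge R_0$, and that $|W|+|W'|+|W''|\le1$ on $[1/2,\infty)$. We show that
\begin{equation}\label{pertR}
\big|\Eb[W](Y)-\Eb[W](X)\big|\le CR^{5d+12}\Delta_{R_0}(Y).
\end{equation}
The function $w(r):=W'(r)/(2r)$ satisfies the hypotheses of Lemma \ref{lem:stress}. Let
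$$
S:=(C_0+2)R,\qquad\Gamma:=\Gamma_S,\qquad\beta:=\beta_S,\qquad\Delta:=\Delta_{3S}(Y).
$$
Then $\beta\le CR^2\Delta$. By compactness we can choose each model $Z_y$, $y\in\Gamma$, so that $Y$ is $\delta_{3S}(y)$-close to it on $B(y,3S)$.

Let $y\in\Gamma$, let $z\in Y\cap B(y,R+1)$ be different from $y$, and put $r=|\pi_yy-\pi_yz|$. Taylor's formula gives
$$
W(|y-z|)=\big(W(r)-r^2w(r)\big)+w(r)|y-z|^2+O\big(\delta_{3S}(y)^2\big).
$$
The sum over $z$ of the first term is an isometry-invariant function $\psi(Z_y,\pi_yy)$ with $|\psi|\le CR^{d+1}$. Taking the trace in \eqref{stress} shows that $\bar\psi=2\Eb[W](X)$. So by Lemma \ref{lem:avg},
\begin{equation}\label{defI}
\begin{gathered}
2\Eb[W](Y)-2\Eb[W](X)=I+O(R^{d+1}\beta+R^d\Delta),\\
I:=\Big\langle1_\Gamma(y)\sum_zw(|\pi_yy-\pi_yz|)\,|y-z|^2\Big\rangle_Y .
\end{gathered}
\end{equation}
We compare $I$ with the following average over $o\in Y$:
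$$
J:=\Big\langle1_\Gamma(o)\sum_{y\ne z\in Y\cap B(o,S)}\omega(Z_o,\pi_oo;\pi_oy,\pi_oz)\,|y-z|^2\Big\rangle_Y .
$$
By (iii) with $u(\pi_oy)=y-\pi_oy$, and by (i), we have $|J|\le CR^{3d+4}\Delta$.

Using \eqref{double}, write $J$ as an average over $y$ of a sum over $o$ and $z$. If $Y\cap B(y,S)\subset\Gamma$, Lemma \ref{lem:compat} allows us to replace $Z_o,\pi_o$ by $Z_y,\pi_y$ in each term. By (i) and (ii), such a point $y$ contributes equally to $I$ and to $J$. The other points have proportion at most $CR^d\beta$, and each of them contributes at most $CR^{3d+6}$ to either average. Thus
$$
|I-J|\le CR^{4d+6}\beta\le CR^{4d+8}\Delta.
$$
Together with \eqref{defI} and Lemma \ref{lem:scales}, this proves \eqref{pertR}.

\medskip
\textbf{Step 2: Dyadic decomposition.}
Use a smooth dyadic partition of unity to write $W=\sum_{j\ge0}W_j$ on $[1/2,\infty)$, where $W_j$ vanishes beyond $2^j$ and has $C^2$-norm at most $C2^{-jq}\|W\|$. Then $|\phi_i(W_j)|\le C2^{j(d+1-q)}\|W\|$, and $W=\Pi W=\sum_j\Pi W_j$. We apply \eqref{pertR} to a multiple of $\Pi W_j$, with $R=C2^j$. Since $(5d+12)+(d+1-q)=-1$, the bounds are summable and give \eqref{pert}.

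If $(V,P)$ is coercive and $\|W\|$ is small, the right-hand side of \eqref{pert} is at most half of $\HH[V,P](Y)-\HH[V,P](X)$. This proves the last statement.
\end{proof}

\section{Shaping the potential and proofs of Theorems \ref{thm1}--\ref{thm3}}\label{sec:shape}

Fix an even function $\chi\in C^\infty(\R)$ which is nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1/2]$, positive on $[0,1)$ and zero on $[1,\infty)$.

\subsection{Removing points that are too close}

\begin{lemma}\label{lem:core}
For every $p>d$ and $C_2>0$ there is $M>0$ with the following property. Suppose that $(V,P)$ is coercive, $|\HH[V,P](X)|\le C_2$, $V(r)\ge-C_2(1+r)^{-p}$ for all $r$, and $V\ge M$ on $(0,1/2]$. Then $(V,P)$ crystallizes to $X$.
\end{lemma}
\begin{proof}
Let $Y$ be a crystal. Choose a lattice of periods $\Lambda_Y$ without nonzero vectors shorter than $1$. Let its cell have volume $v$ and contain $n$ points of $Y$. The excess enthalpy per cell is
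$$
\mathrm{Exc}(Y):=n\,\Eb[V](Y)+Pv-n\,\HH[V,P](X).
$$
Let $y\in Y$ maximize $k:=\sharp(Y\cap B(y,1/2))$. Every set of diameter less than $1/2$ contains at most $k$ points of $Y$, so $\sum_{z\in Y}(1+|y-z|)^{-p}\le Ck$. If $k\ge2$, removing $y+\Lambda_Y$ leaves a nonempty set and lowers $\mathrm{Exc}$ by at least $(k-1)M-CC_2k-C_2$. This is at least $1$ when $M$ is large.

After $j\ge0$ such removals we reach a separated crystal $Y'$ with $\mathrm{Exc}(Y)\ge\mathrm{Exc}(Y')+j$. At a point of $Y'$, the values of $\delta_R$ computed in $Y$ and in $Y'$ agree unless a removed point lies within distance $R+1$. Since $Y'$ is separated, this happens for at most $C_Rj$ points per cell. By coercivity,
$$
n\Delta_R(Y)\le(n-j)\Delta_R(Y')+C_Rj\le C_R\big(\mathrm{Exc}(Y')+j\big)\le C_R\,\mathrm{Exc}(Y).\qedhere
$$
\end{proof}

\subsection{Neutral functions with a prescribed shape}
Let $p>d+2$, and let $f$ be smooth on $[0,\infty)$ with $f^{(j)}(r)=O(r^{-p-j})$ for $j=0,1,2$. We distinguish two shapes.
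\begin{itemize}
\item[(I)] On $[1/2,\infty)$, $f'$ has exactly one zero $r_0$. Moreover $r_0>1$, $f''(r_0)>0$, and $f''(r)\le-cr^{-p-2}$ for some $c>0$ and all large $r$.
\item[(II)] $f''(r)\ge cr^{-p-2}$ on $[1/2,\infty)$ for some $c>0$.
\end{itemize}
Each shape is preserved when a small multiple of a Schwartz function is added.

\begin{lemma}[one well]\label{lem:well}
There is a neutral function $f$ of shape {\rm(I)} with $\hat f(0)=0$.
\end{lemma}
\begin{proof}
The function $(1+|x|^2)^{1-p/2}$ is integrable, and it is a positive multiple of
$$
\int_0^\infty e^{-t(1+|x|^2)}t^{p/2-2}\,dt.
$$
So its Fourier transform is positive and continuous, and away from the origin it is smooth and rapidly decreasing with all derivatives. Its Laplacian is $-(p-2)f_0$, where
$$
f_0(r)=\frac{p}{(1+r^2)^{p/2+1}}-\frac{p-d}{(1+r^2)^{p/2}},\qquad f_0'(r)=\frac{p\,r\,\big((p-d)r^2-(d+2)\big)}{(1+r^2)^{p/2+2}} .
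$$
Thus $\hat f_0\ge0$ and $\hat f_0(0)=0$. The only zeros of $f_0'$ in $[0,\infty)$ are $0$ and one positive number, and both are simple.

Define $f_1$ by $\hat f_1(\xi)=\hat f_0(\xi)\chi(|\xi|/T)$. As $T\to\infty$, the radial function $f_1-f_0$ tends to zero in the Schwartz space. Hence, for large $T$, $f_1'$ also has exactly one positive zero, which is a nondegenerate minimum of $f_1$. Moreover $f_1''\sim f_0''$ at infinity. Take $f:=f_1(\cdot/L)$, with $L$ so large that $T/L<\min\K$ and the minimum lies beyond $1$.
\end{proof}

A smooth positive definite function is concave near the origin, so dilation cannot give shape (II). Instead we cut narrow notches into the Fourier transform of a convex function. The decay of the Fourier transform of a sphere, which requires $d\ge2$, makes the resulting errors small.

\begin{lemma}[convexity]\label{lem:convex}
There is a neutral function $f$ of shape {\rm(II)}.
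\end{lemma}
\begin{proof}
Let
$$
\varphi(r):=(1+r)^{-p}=\frac1{\Gamma(p)}\int_0^\infty e^{-tr}t^{p-1}e^{-t}\,dt.
$$
The Fourier transform of $e^{-t|x|}$ is $c_d\,t\,(t^2+4\pi^2|\xi|^2)^{-(d+1)/2}$. Hence $\hat\varphi>0$ and $|\partial^\alpha\hat\varphi(\xi)|\le C_\alpha|\xi|^{-d-1-|\alpha|}$ for $\xi\ne0$. For $L\ge1$ put $f_L:=\varphi+L\varphi(\cdot/L)$. Its transform $\hat\varphi(\xi)+L^{d+1}\hat\varphi(L\xi)$ satisfies the same bounds, uniformly in $L$. Define $f$ by
$$
\hat f(\xi):=\hat f_L(\xi)\,\chi(|\xi|/T)\Big(1-\sum_{k\in\K,\ k\le T}\chi\big(L(|\xi|-k)\big)\Big).
$$
We fix $T\ge1$ first and $L$ afterwards. For large $L$ the terms of the sum have disjoint supports, away from the origin. Then $\hat f$ is continuous, nonnegative and compactly supported, and it vanishes for $|\xi|\in\K$. Write
$$
f=f_L-h-\sum_{k\le T}n_k,
$$
where $\hat h=\hat f_L\,(1-\chi(|\xi|/T))$ and $n_k$ comes from the notch at $k$.

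For $|\gamma|\le2\le|\alpha|$, the $L^1$-norm of $\partial^\alpha(\xi^\gamma\hat h)$ is at most $C_\alpha/T$. Therefore $|h^{(j)}(r)|\le CT^{-1}r^{-p-2}$ for $r\ge1/2$ and $j\le2$, uniformly in $L$. Fix $T$ so that $|h''|\le\varphi''/2$ on $[1/2,\infty)$.

Let $\sigma$ be the surface measure of the unit sphere. In polar coordinates,
$$
n_k(r)=\int a_k(t)\,\hat\sigma(tr)\,dt,\qquad \operatorname{supp}a_k\subset[k-1/L,k+1/L],\quad|a_k^{(m)}|\le C_mL^m.
$$
For $s$ bounded away from $0$ we have $\hat\sigma(s)=\sum_\pm e^{\pm2\pi is}b_\pm(s)$, with $|b_\pm^{(m)}(s)|\le C_ms^{-(d-1)/2-m}$; see \cite[Chapter VIII]{St}. Integrating by parts $m\ge0$ times in $t$, we get $|n_k^{(j)}(r)|\le C_mL^{-1}r^{-(d-1)/2}(L/r)^m$. Consequently
$$
\sum_{k\le T}|n_k^{(j)}(r)|\le Cr^{-1/2}L^{-1}(1+r/L)^{-p-2}\qquad(r\ge1/2,\ j\le2),
$$
with $C$ independent of $L$. On the other hand,
$$
f_L''(r)=\varphi''(r)+p(p+1)L^{-1}(1+r/L)^{-p-2}.
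$$
The second term dominates $\sum_k|n_k''|$ for $r\ge r_2$, where $r_2$ does not depend on $L$. On $[1/2,r_2]$ we have $\sum_k|n_k''|\le C/L\le\varphi''/4$ once $L$ is large. Thus $f''\ge\varphi''/4$ on $[1/2,\infty)$. The same estimates give $f^{(j)}=O(r^{-p-j})$ for $j\le2$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:mainproof}
In both theorems (iii) implies (ii) by \eqref{cryst}, and (ii) implies (i) by \eqref{defm}. Assume (i).

\medskip
\textbf{Step 1: The shape.}
Let $p:=q+1$. Take $U$ from Proposition \ref{prop:coercive}. Take $f$ from Lemma \ref{lem:well} in Case I and from Lemma \ref{lem:convex} in Case II. Set
$$
V_0:=f+\ep U,\qquad P:=P_f+\ep P_0,
$$
with $\ep>0$ so small that $V_0$ has the same shape as $f$. By \eqref{neutral}, $(V_0,P)$ is coercive. We have $P=0$ in Case I and $P>0$ in Case II.

\medskip
\textbf{Step 2: Finite range.}
Let
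$$
V_T(r):=\int_r^\infty(t-r)V_0''(t)\chi(t/T)\,dt,\qquad V_*:=V_0+\Pi(V_T-V_0).
$$
Since $p=q+1$, we have $\|V_T-V_0\|=O(1/T)$. By Proposition \ref{prop:pert}, $(V_*,P)$ is coercive for large $T$.

Fix $r_3$ so large that, on $[r_3,\infty)$, the functions $B_i$ vanish and $V_0''$ has constant sign. On this half-line $V_*=V_T$. So $V_*$ vanishes on $[T,\infty)$, and on $[r_3,T)$ the derivatives $V_*''$ and $V_*'$ have the same strict signs as $V_0''$ and $V_0'$. On $[1/2,r_3]$ we have $V_*\to V_0$ in $C^2$. Thus, for large $T$, $V_*$ satisfies the sign conditions of (iii) on $[1/2,\infty)$, with $r_1=T$, and with $r_0>1$ in Case I.

\medskip
\textbf{Step 3: The core.}
The function $\Vc(r):=\int_r^\infty(t-r)t^{-3}\chi(t)\,dt$ is smooth, vanishes on $[1,\infty)$, and tends to $+\infty$ at $0$. The functions $\Vc$, $-\Vc'$ and $\Vc''$ are nonnegative, and they are bounded below by a positive constant on $(0,1/2]$. Since $V_*$ is smooth up to $0$, the potential
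$$
V:=V_*+M'\Vc
$$
satisfies the sign conditions of (iii) on $(0,\infty)$ for large $M'$. Adding the core does not change the energy of $X$ and does not lower any other energy, so $(V,P)$ is coercive.

Choose $C_2$, independent of $M'$, with $2|\HH[V,P](X)|\le C_2$ and $2V\ge-C_2(1+r)^{-q}$. Let $M$ be given by Lemma \ref{lem:core} for $q$ and $C_2$. We take $M'$ so large that $V\ge2M$ on $(0,1/2]$. Then $(V,P)$ crystallizes to $X$, which proves (iii).

\medskip
\textbf{Step 4: Finite configurations.}
In Case I, let $Y$ be finite, and apply \eqref{cryst} to $Y+L\Z^d$ with $L$ large. Since $P=0$, this gives \eqref{finite}, and hence the lower bound in \eqref{thermo}. For the upper bound, take $N$ points of $X$ nearest to the origin. Only $O(N^{1-1/d})$ of them interact with the rest of $X$. \qed

\begin{rmk}[why uniqueness matters]
For $f$ as in Lemma \ref{lem:well}, the one-well potential $f+\Vc$ satisfies \eqref{thermo} for every crystal $X$, extremal or not. This follows from \eqref{neutral} as in Step 4. The energy asymptotics alone therefore do not single out a structure, which is why we ask for \eqref{cryst}.
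\end{rmk}

\begin{rmk}[monotonicity of finite order]
In Case II, fix $k\ge1$. Take for $f$ the function obtained from $(1+r^2)^{-p/2}$ by the cutoff and dilation of Lemma \ref{lem:well}. If $T$ is large and $\ep$ is small, then $V=f+\ep U+M'(1-r^2)_+^{k+1}$ satisfies
$$
(-1)^j\frac{d^j}{ds^j}V(\sqrt s)>0\qquad(0\le j\le k).
$$
For large $M'$ it crystallizes to $X$ at a positive pressure, by Lemma \ref{lem:core}. With $X=\Z^2$, this shows that complete monotonicity in the universal optimality of the triangular lattice cannot be replaced by monotonicity of any finite order.
\end{rmk}

\subsection{Proof of Theorem \ref{thm3}}
Let $(V,P)$ and $M$ be as in Subsection \ref{sec:mainproof}. We first prove the following claim.

\medskip
\emph{Claim: Let $\widetilde V\in C^2(0,\infty)$ satisfy $\widetilde V\ge M$ on $(0,1/2]$, and let $\|\widetilde V-V\|$ be small. If $X$ is in equilibrium for $(\widetilde V,\widetilde P)$, with $\widetilde P=0$ in Case I, then $(\widetilde V,\widetilde P)$ crystallizes to $X$.}

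\medskip
Put $\tau:=1$ in Case I and $\tau:=\widetilde P/P$ in Case II. Since $X$ is in equilibrium for $(V,P)$, \eqref{equil} gives $\tau=1+O(\|\widetilde V-V\|)$. The function $\widetilde V/\tau-V$ has small norm, and $X$ is in equilibrium for it at pressure $0$. By Proposition \ref{prop:pert}, $(\widetilde V/\tau,P)$ is coercive, and hence so is $(\widetilde V,\widetilde P)$. The hypotheses of Lemma \ref{lem:core} hold with the same $C_2$, and the claim follows.

Part (a) is the claim for $\widetilde V=V+W$. For (b), take $\widetilde V(r)=(V+W)(tr)$. If $\ep$ and $|t-1|$ are small, then $\|\widetilde V-V\|$ is small and $\widetilde V\ge M$ on $(0,1/2]$. Since $X$ is symmetric, the forces in \eqref{equil} vanish and the matrix in \eqref{equil} is a multiple of the identity. So $X$ is in equilibrium for $(\widetilde V,\widetilde P)$, for some $\widetilde P$ close to $P$. After rescaling, this settles Case II.

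In Case I, the function $t\mapsto\Eb[V](tX)$ has a strict minimum at $t=1$. For small $\ep$, the function $t\mapsto\Eb[V+W](tX)$ therefore has a critical point as close to $1$ as we wish. For that $t$ we have $\widetilde P=0$, and the claim applies. \qed

\section{Extremal crystals and proof of Theorem \ref{thm4}}

Suppose that \eqref{mix} holds. We record three consequences.
\begin{enumerate}
\item[(1)] All distances of each $Y_i$ belong to $\D$.
\item[(2)] $\rho_X=\sum_i\lambda_i\rho_{Y_i}$, as we see by counting points in large balls.
\item[(3)] If $\xi\neq0$ and $s_{Y_i}(\xi)\ne0$, then $|\xi|\in\K$.
\end{enumerate}
For (3), take $g$ as in Case I. By \eqref{neutral}, $X$ minimizes $\Eb[g*g]$. So each $Y_i$ does too, and the right-hand side of \eqref{neutral} vanishes for $Y_i$.

A crystal contained in a copy of $X$ has periods commensurable with those of that copy. So it has smaller density unless it is the whole copy. By (2), \emph{to prove that $X$ is extremal it suffices to show that every $Y_i$ is contained in a copy of $X$.}

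\subsection{Cubic structures}
Let $\mathsf D_n:=\{x\in\Z^n:\sum x_j\text{ is even}\}$ and $v_0:=(1,1,1)$. Extremality does not depend on the scale, and we use the representatives
$$
\Z^3,\qquad\mathrm{FCC}=\mathsf D_3,\qquad\mathrm{BCC}=2\Z^3\cup(v_0+2\Z^3),\qquad\mathrm{Dia}=2\mathsf D_3\cup(v_0+2\mathsf D_3).
$$

\begin{lemma}[competitors lie in $\Z^3$]\label{lem:Z3}
Let $X\subset\Z^3$ be invariant under $\Lambda=4\Z^3$. Then every $Y_i$ in \eqref{mix} is congruent to a subset of $\Z^3$.
\end{lemma}
\begin{proof}
Let $Y=Y_i$, translated so that $0\in Y$, and let $L$ be the additive group generated by $Y$. By (1), $|y|^2$ and $2y\cdot z$ are integers for $y,z\in Y$. So the squared lengths in $L$ are integers, $L$ is a lattice, and $2L\subset L^*$.

For $\xi\in L^*$ we have $s_Y(\xi)=1$. By (3), $16|\xi|^2$ is a sum of three integer squares. In particular $32L^*\subset L$. Thus $L\otimes\Z_p$ is unimodular for every odd prime $p$, and the Gram determinant $\det L$ is a power of $2$, with an exponent in $\Z$.

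All values of the rational quadratic space $\Q L=\Q L^*$ are sums of three rational squares, so $7$ is not a value. This space represents $7$ over $\R$. It also represents $7$ over $\Q_p$ for odd $p$, since it is isotropic there. By the Hasse--Minkowski theorem it does not represent $7$ over $\Q_2$. A ternary form over $\Q_2$ fails to represent $a\neq0$ only if it is anisotropic and $-a$ equals its determinant up to a square \cite[Chapter IV, \S2]{Se}. Since $-7$ is a square in $\Q_2$, $\det L$ is an even power of $2$.

So $\Q L$ has the same determinant modulo squares as $x^2+y^2+z^2$, the same signature, and the same anisotropic primes. For ternary forms these data determine the Hasse invariants, and the two spaces are isometric over $\Q$ \cite[Chapter IV, \S3]{Se}. After an orthogonal map, $L\subset\Q^3$.

A sum of three integer squares which are not all even is not divisible by $4$. Hence the coordinates of vectors of $L$ have odd denominators. Let $L'\supset L$ be the lattice of all vectors of $\Z[1/2]\,L$ whose coordinates have odd denominators. Then $L'\otimes\Z_2=\Z_2^3$, and $L'\otimes\Z_p=L\otimes\Z_p$ for odd $p$. So $L'$ is an integral unimodular lattice of rank $3$, and it is therefore congruent to $\Z^3$ (see \cite{CS}).
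\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}(a)]
For the four cubic structures we may assume $0\in Y_i\subset\Z^3$. This settles $X=\Z^3$. For FCC the squared distances are even, so $Y_i\subset\mathsf D_3$. For BCC they are $0$ or $3$ modulo $4$. So the coordinates of each point of $Y_i$ are all even or all odd, and $Y_i\subset\mathrm{BCC}$.

For diamond the squared distances are $0$ or $3$ modulo $8$, so again $Y_i\subset\mathrm{BCC}$. Two points of the same parity differ by a vector $2v$ with $|v|^2$ even, that is, by a vector of $2\mathsf D_3$. Every vector with odd coordinates lies in $\pm v_0+2\mathsf D_3$. Hence $Y_i\subset\mathrm{Dia}$ or $Y_i\subset-\mathrm{Dia}$.

For $X=\Z^2$, relation \eqref{mix} gives $m_{\Z^3}=\sum_i\lambda_im_{Y_i\times\Z}$. So $Y_i\times\Z$ is a copy of $\Z^3$ with a vertical axis, and $Y_i$ is a copy of $\Z^2$.

For the triangular lattice $\mathsf A_2$, each point of $Y_i$ has at most six neighbors at the minimal distance $1$. By \eqref{mix} each has exactly six, and $Y_i$ is a copy of $\mathsf A_2$.

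For the hexagonal close packing, in the same way each point of $Y_i$ has exactly twelve neighbors at distance $1$, since the kissing number of $\R^3$ is twelve. Hales \cite{H} proved that a packing in which every ball touches twelve others is a stacking of hexagonal layers. In such a stacking each point has at most two points at distance $\sqrt{8/3}$, with equality everywhere only for the hexagonal close packing. By \eqref{mix} equality holds everywhere in $Y_i$.
\end{proof}

\subsection{Honeycomb, kagome and $\Z^d$}
We identify $\mathsf A_2$ with the ring of integers of $\Q(\sqrt{-3})$. The honeycomb is $\mathsf A_2\setminus\sqrt{-3}\,\mathsf A_2$, and the kagome structure is $\mathsf A_2\setminus2\mathsf A_2$.

\begin{proof}[Proof of Theorem \ref{thm4}(b) and (c)]
In each of the quotients $\mathsf A_2/\sqrt{-3}\,\mathsf A_2$, $\mathsf A_2/2\mathsf A_2$ and $\mathsf D_4^*/\mathsf D_4$, the nonzero cosets are images of each other under orthogonal maps. The lattice $\Z^4$ is the union of two cosets of $\mathsf D_4$. This gives the classical identities (see \cite[Chapter 4]{CS})
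$$
m_{\mathrm{hon}}=\tfrac12m_{\mathsf A_2}+\tfrac12m_{\sqrt{-3}\mathsf A_2},\qquad
m_{\mathrm{kag}}=\tfrac23m_{\mathsf A_2}+\tfrac13m_{2\mathsf A_2},\qquad
m_{\Z^4}=\tfrac23m_{\mathsf D_4}+\tfrac13m_{\mathsf D_4^*}.
$$
So these three crystals are not extremal. Taking products with $\Z^{d-4}$ proves (c).

Now let $X$ be the honeycomb or the kagome structure, and let \eqref{mix} hold with $\rho_{Y_i}=\rho_X$. Since $\rho_X\cdot3\pi/4>1$, the discs of diameter $\sqrt3$ centered at the points of $Y_i$ overlap. So the distance $1$ occurs, and we may assume $0,1\in Y_i\subset\mathbb C$. Each $y\in Y_i$ has $y\bar y\in\Z$ and $y+\bar y\in\Z$. As in Lemma \ref{lem:Z3}, $Y_i$ generates a lattice. Hence $Y_i$ lies in the ring of integers $\mathcal O$ of a single imaginary quadratic field. Being periodic, it contains $n\mathcal O$ for some $n\ge1$.

If this field were not $\Q(\sqrt{-3})$, Dirichlet's theorem would give a prime $p\equiv2\pmod3$ which splits in it. Some element of $n\mathcal O$ would then have a squared length of odd $p$-adic valuation. No squared length in $\mathsf A_2$ has this property, so this contradicts (1). Thus $Y_i\subset\mathsf A_2$.

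For a crystal $Y\subsetneq\mathsf A_2$ with complement $Z$, double counting the pairs in $Y\times Z$ at a given distance yields
$$
\rho_Ym_Y-\rho_Zm_Z=(\rho_Y-\rho_Z)\,m_{\mathsf A_2}.
$$
Since the densities agree, \eqref{mix} passes to the complements. The complement of $X$ is a triangular lattice, which is extremal. So $\mathsf A_2\setminus Y_i$ is a copy of it. It is a translate, because $\mathsf A_2$ has exactly six vectors of length $\sqrt3$ and six of length $2$. Hence $Y_i$ is a translate of $X$.
\end{proof}

\subsection{Arbitrary space groups}
We call a finite set \emph{generic} over a countable subfield $\mathbb F\subset\R$ if the coordinates of its points are algebraically independent over $\mathbb F$. The next lemma, proved in Appendix \ref{app}, is a variant of the reconstruction of generic configurations from unlabeled distances \cite{BK}.

\begin{lemma}[generic clusters]\label{lem:generic}
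Let $Q\subset\R^d$ be generic over $\Q$. A finite set with at least $\max\{5,d+2\}$ points, all of whose distances occur in $Q$, is congruent to a subset of $Q$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm4}(d)]
Let $G$ be a crystallographic group, and let $\mathbb F$ be the field generated by the coefficients of its elements. Choose $x_0$ and $\delta>0$ with $|\gamma x_0-x_0|>4\delta$ for all $\gamma\in G\setminus\{\mathrm{id}\}$. Let $Q=\{c_1,\dots,c_k\}\subset B(x_0,\delta/2)$ be generic over $\mathbb F$, with $k=2(d+1)^2+d+3$. Put $X:=GQ$. Each distance in $X$ is either a distance of $Q$, and less than $\delta$, or it is larger than $3\delta$.

\medskip
\emph{Claim: If $T$ is an isometry and $|c_i-Tc_j|\in\D$ for all $i,j$, then $T\in G$.}

\medskip
Each $|c_i-Tc_j|^2$ equals some $|c_a-\gamma c_b|^2$ with $\gamma\in G$. The coefficients of $T$ are rational functions of $c_1,\dots,c_{d+1}$ and of these numbers for $i,j\le d+1$. So they lie in the field $\mathbb F'$ generated over $\mathbb F$ by the coordinates of at most $k-2$ points of $Q$. The remaining points are generic over $\mathbb F'$. Let $c_i,c_j$ be two of them. The equality $|c_i-Tc_j|^2=|c_a-\gamma c_b|^2$ is then a polynomial identity in the remaining points. This forces $\{a,b\}=\{i,j\}$ and $T=\gamma^{\pm1}$, which proves the claim.

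Let $T$ be a symmetry of $X$. After composing it with a long translation in $G$, we have $TQ\cap Q=\emptyset$, and the claim gives $T\in G$. So $G$ is the full symmetry group of $X$.

Now suppose that \eqref{mix} holds. By (1), the relation $|y-z|<\delta$ is an equivalence relation on $Y_i$. By Lemma \ref{lem:generic} its classes have at most $k$ points. Summing \eqref{mix} over $r<\delta$ shows that they all have exactly $k$ points, so they are copies of $Q$. After an isometry, one class is $Q$. By the claim every other class is $\gamma Q$ for some $\gamma\in G$. Thus $Y_i\subset X$, and $X$ is extremal.
\end{proof}

\appendix
\section{Proof of Lemmas \ref{lem:near}, \ref{lem:finrig} and \ref{lem:generic}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:near}]
We may take $y=0$. Suppose that the statement fails with $R_1=C_1=j$ and $\ep_1=1/j$, for sets $Z_j,Z_j'$ and numbers $\ep_j\le1/j$. The copies of a crystal are parametrized by a compact set of isometries. So along a subsequence $Z_j=S_jZ$ and $Z_j'=S_j'Z'$, where $Z,Z'\in\F$ and the isometries $S_j,S_j'$ tend to the identity. Passing to the limit gives $Z=Z'$. Hence $T_j:=S_j'S_j^{-1}$ maps $Z_j$ onto $Z_j'$ and tends to the identity.

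Fix affinely independent points $x^0,\dots,x^d\in Z$. For large $j$, $T_jS_jx^i$ is the point of $Z_j'$ nearest to $S_jx^i$, so $|T_jS_jx^i-S_jx^i|\le\ep_j$. An affine map is controlled by its values at these $d+1$ points. Therefore $|T_jx-x|\le C\ep_j(1+|x|)$ with $C$ independent of $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:finrig}]
We may assume that $x_0=z_0=0$ and that $x_1,\dots,x_d$ is a basis. By polarization, $z_i\cdot z_j=x_i\cdot x_j+O(\ep)$. The linear map $S$ with $Sx_i=z_i$ for $i\le d$ satisfies $S^{\mathsf T}S=\mathrm{Id}+O(\ep)$. By the polar decomposition, $S=T+O(\ep)$ with $T$ orthogonal. Then $(z_j-Tx_j)\cdot Tx_i=O(\ep)$ for all $j$ and all $i\le d$, which gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:generic}]
Let $Q=\{c_1,\dots,c_k\}$, and let $\{z_0,\dots,z_n\}$ be the given set, so that $n>d$ and $n\ge4$. For $i\neq j$ let $e_{ij}=\{a,b\}$ be the pair with $|z_i-z_j|=|c_a-c_b|$. For $t\in\R^k$ put $l_{ij}(t):=\pm(t_a-t_b)$ and $l_{ii}:=0$. Consider the symmetric $n\times n$ matrix
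$$
H(t):=\tfrac12\big(l_{0i}(t)^2+l_{0j}(t)^2-l_{ij}(t)^2\big)_{1\le i,j\le n}.
$$
Let $r_m$ be the maximal rank of $H(t^1)+\dots+H(t^m)$. If $t^s$ lists the $s$-th coordinates of the points of $Q$, then $H(t^1)+\dots+H(t^d)$ is the Gram matrix of the vectors $z_i-z_0$. Its minors of order $d+1$ vanish, and by genericity they vanish identically. So $r_d\le d<n$.

We claim that $r_m<n$ implies $r_{m+1}>r_m$. Suppose not. Let $H_0$ be a sum of $m$ terms with rank $r_m$, and let $v\ne0$ lie in its kernel. Then $H_0+sH(t)$ has rank at most $r_m$ for all $s>0$ and all $t$. Expanding the determinant of this form on $\operatorname{range}(H_0)\oplus\R v$ to first order in $s$ gives $v\cdot H(t)v=0$ for all $t$. The polynomials $(t_a-t_b)^2$, $a<b$, are linearly independent. So this identity remains true when each of them is replaced by $1$. That replacement turns $H$ into the Gram matrix of a regular simplex, which is positive definite. This contradiction proves the claim.

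It follows that $r_1<\dots<r_d\le d$, so $r_1\le1$. By Heron's formula, for distinct $i,j,h$ the product of the four linear forms $l_{ij}\pm l_{jh}\pm l_{ih}$ vanishes identically. So one of them is zero, which means that $e_{ij},e_{jh},e_{ih}$ are the three edges of a triangle. The pairs $e_{01},\dots,e_{0n}$ are therefore distinct and meet pairwise. Since $n\ge4$, they have a common index $a_0$. Writing $e_{0i}=\{a_0,a_i\}$, we get $e_{ij}=\{a_i,a_j\}$. Thus $z_i\mapsto c_{a_i}$ preserves all distances.
\end{proof}

\section{List of notations}
\begin{center}
\begin{tabular}{rl}
$m_Y$, $\Eb[V](Y)$ & distance distribution and energy per particle, \eqref{defm}\\
$\HH[V,P](Y)$ & enthalpy per particle\\
$\delta_R(y)$, $\Delta_R(Y)$ & local distance from $X$ and its mean square, \eqref{defdelta}\\
$\D$, $\K$ & distances of $X$ and lengths in its dual lattice, \eqref{DK}\\
$\Sigma$, $\F(\D,\K)$ & allowed frequencies and competitors, Theorem \ref{thm:rigid}\\
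$\Gamma_R$, $\beta_R$ & points with a model and proportion of the others, Subsection \ref{sec:models}\\
$Z_y$, $\pi_y$ & model of $y$ and nearest-point map, Subsection \ref{sec:models}\\
$s_Y$, $P_f$ & Fourier coefficients and pressure of a neutral $f$, Subsection \ref{sec:penal}\\
$\|W\|$, $\Pi$ & norm \eqref{norm} and projection onto equilibrium potentials \eqref{proj}
\end{tabular}
\end{center}

\end{document}
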